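\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[textwidth=15.2cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}

\title{Decomposing a Locally Sparse Graph into Independent Transversals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
An \emph{independent transversal} of a multipartite graph is an independent set with one vertex in each part. We prove the conjecture of Loh and Sudakov that if all parts have size $n$, the maximum degree is at most $(1-\eps)n$, and every vertex has $o(n)$ neighbors in each part, then the vertex set splits into $n$ independent transversals. Consequently, the list packing number and the correspondence packing number of a graph of maximum degree $\Delta$ are at most $(1+o(1))\Delta$, which is asymptotically sharp.

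\vskip 12pt
\noindent {\bf 2020 MR subject classifications. }{05C15, 05C69, 05D40}
\end{abstract}

\section{Introduction}

Graphs are finite and simple throughout, and $[n]=\{1,\ldots,n\}$. Let $G$ be a graph of maximum degree $\Delta$ whose vertices are divided into independent parts of size $n$. A \emph{strong coloring} of $G$ is a proper coloring with colors from $[n]$ in which each part receives all $n$ colors. Every color class is then an \emph{independent transversal}, that is, an independent set with one vertex in each part. Alon \cite{alon92} proved that a strong coloring exists once $n$ exceeds a constant multiple of $\Delta$. Haxell \cite{haxell04,haxell08} showed that $n\geq 3\Delta-1$ is enough, and later that $n\geq(11/4+o(1))\Delta$ is enough. On the other hand, for $n=2\Delta-1$ there may be no independent transversal at all \cite{szabo}.

The \emph{local degree} of $G$ is the largest number of neighbors that a vertex has in one part. Loh and Sudakov \cite{loh}, extending a theorem of Reed and Sudakov \cite{reed}, showed that if the local degree is $o(\Delta)$, then $n\geq(1+o(1))\Delta$ guarantees one independent transversal. They conjectured that the same hypotheses guarantee a strong coloring. The closest result that we know is due to Chakraborti and Tran \cite{chak}, who found $(1-o(1))n$ disjoint independent transversals.

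An important source of such graphs is list coloring. An \emph{$n$-fold cover} of a graph $H$ is obtained by replacing each vertex with a part of size $n$ and each edge with a matching between the two parts. An assignment $L$ of $n$-element lists gives a cover: the part of $v$ is $\{v\}\times L(v)$, and the matchings join equal colors. A strong coloring of this cover is an \emph{$L$-packing}, a family of $n$ proper $L$-colorings of $H$ no two of which agree at any vertex. The \emph{list packing number} $\chi_l^\star(H)$ is the least $n$ such that every such $L$ has a packing. The \emph{correspondence packing number} $\chi_c^\star(H)$ is the least $n$ such that every $n$-fold cover has a strong coloring. Cambie, Cames van Batenburg, Davies and Kang \cite{cambie1,cambie2} proved that $\chi_l^\star(H)\leq\chi_c^\star(H)\leq 2\Delta-2$ for graphs of maximum degree $\Delta\geq4$. They conjectured that
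\begin{equation}\label{eq:conj}
\chi_l^\star(H)\leq\Delta+1,\qquad \chi_c^\star(H)\leq 2\left\lceil(\Delta+1)/2\right\rceil .
\end{equation}
Covers of the complete graph $K_k$ were considered earlier by Fischer \cite{fischer} and by K\"uhn and Osthus \cite{kuhn}, whose conjecture says that $\chi_c^\star(K_k)\leq k+1$. Yuster \cite{yuster} proved $\chi_c^\star(K_k)\leq1.78k$ for large $k$.

We prove the conjecture of Loh and Sudakov (Theorem~\ref{thm:main}): for every $\eps>0$ there is $\gamma>0$ such that
$$
\Delta\leq(1-\eps)n\ \text{ and }\ \text{local degree}\leq\gamma n
\quad\Longrightarrow\quad G\text{ has a strong coloring}.
$$
The number of parts is arbitrary. It follows that $\chi_l^\star(H)\leq\chi_c^\star(H)\leq(1+o(1))\Delta(H)$. Thus both conjectures in \eqref{eq:conj} and the Fischer--K\"uhn--Osthus conjecture hold asymptotically.

Part of our proof resembles the argument of Li, Shao, Petrov and Gordeev \cite{li} for toroidal grids. They express a coefficient of the graph polynomial, a signed sum over cyclic sequences of colorings, through a power of a transfer matrix. They then use the fact that the eigenvalues of an antihermitian matrix cannot cancel in the trace of an even power. In this way Petrov and Gordeev \cite{petrov} showed that the Cartesian product $C_{2k}\Box K_n$ is $n$-choosable for $n\geq3$, which yields list packings of even cycles. For general $H$ the signs are an obstacle: the corresponding coefficient for $K_n\Box K_n$ vanishes for odd $n\geq3$ \cite{alontarsi}. We do not use the graph polynomial, but our proof also has two matrix steps. A power of a transfer matrix counts the cyclic recolorings which repair an uncolored vertex, and the trace of an even power of an antihermitian matrix certifies that there are many of them. The partial coloring to be repaired comes from a random process with a bounded number of rounds.

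Section 2 fixes the terminology and recalls three probabilistic tools. Section 3 contains the proofs, and Section 4 records what remains open.

\section{Preliminaries}

\begin{definition}
An $(n,D,d)$-system is a graph $G=(V,E)$ together with a partition of $V$ into independent parts of size $n$, such that the maximum degree is at most $D$ and the local degree is at most $d$.
\end{definition}

We write $N(x)$ for the neighborhood of $x$ in $G$ and $P(x)$ for the part containing $x$. A \emph{partial coloring} assigns colors from $[n]$ to some of the vertices, so that two colored vertices get different colors whenever they are adjacent or lie in the same part. A color is \emph{missing} in a part if no vertex of the part has it.

We use the Local Lemma in the following form. It is the general form \cite[Lemma 5.1.1]{alonspencer} with the weight of each event equal to twice its probability.

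\begin{theorem}[Local Lemma]\label{thm:lll}
Consider finitely many events, each determined by a specified subset of a family of independent random variables. Say that two events overlap if they coincide or their subsets meet. If, for each event, the probabilities of the events overlapping it add up to at most $1/4$, then with positive probability none of the events occurs.
\end{theorem}

\begin{theorem}[Bounded differences, \cite{mcdiarmid}]\label{thm:mcd}
Let $Y$ be a function of finitely many independent random variables, and suppose that altering the $i$-th variable changes $Y$ by at most $c_i$. Then $\PP(|Y-\EE Y|>s)\leq2\exp(-2s^2/\sum_i c_i^2)$ for all $s>0$.
\end{theorem}

The last tool follows from Hoeffding's comparison of sampling with and without replacement, applied to the moment generating function in each part.

\begin{theorem}[\cite{hoeffding}]\label{thm:hoef}
In each part of size $n$ choose a uniformly random $m$-element subset, independently for different parts. For a non-empty set $W$ of vertices and $s>0$, the probability that more than $|W|m/n+s$ vertices of $W$ are chosen is at most $\exp(-2s^2/|W|)$.
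\end{theorem}

\section{Main results}

We begin with the matrix estimate. It resembles the non-cancellation argument of \cite{li}, and it is the familiar link between $4$-cycles and discrepancy in quasirandom graphs \cite{chung}. For a real square matrix $B$, put
$$
A(B)=\begin{pmatrix}0&B\\-B^{\top}&0\end{pmatrix}.
$$
Since $A(B)^2$ is block diagonal with blocks $-BB^\top$ and $-B^\top B$, we have
\begin{equation}\label{eq:trace}
\tr A(B)^4=2\sum_{x,y,i,j}B_{x,i}B_{y,i}B_{y,j}B_{x,j}.
\end{equation}

\begin{lemma}\label{lem:trace}
Let $M$ be an $n\times n$ matrix of zeros and ones, and let $Q$ be a real $n\times n$ matrix with all entries at least $\eps$. If row $x$ of $M$ has $r_x$ ones and column $x$ has $c_x$ ones, then
$$
(M^3)_{x,x}\geq\eps\, r_xc_x-n\left(\tr A(M-Q)^4\right)^{1/4}.
$$
\end{lemma}

\begin{proof}
Put $B=M-Q$. The matrix $A(B)$ is antihermitian, so the fourth powers of its eigenvalues are non-negative and the largest of them equals $\|A(B)\|^4=\|B\|^4$, where $\|\cdot\|$ is the operator norm. Hence $\|B\|^4\leq\tr A(B)^4$. Let $u^\top$ be row $x$ of $M$ and let $v$ be column $x$. Both vectors have length at most $\sqrt n$, so
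\[
(M^3)_{x,x}=u^\top Qv+u^\top Bv\geq\eps\, r_xc_x-n\|B\|.\qedhere
\]
\end{proof}

Let $\phi$ be a partial coloring of a system. Extend it to a map $\psi:V\to[n]$ which is bijective on each part, by handing out the missing colors to the uncolored vertices arbitrarily. The map $\psi$ need not be proper. The \emph{transfer matrix} $M_P$ of a part $P$ has rows and columns indexed by $P$, and
$$
(M_P)_{y,z}=\begin{cases}1,&\text{if no neighbor of $y$ has color $\psi(z)$ under $\phi$},\\0,&\text{otherwise}.\end{cases}
$$
From now on we fix $0<\eps<1$ and put $\eta=10^{-5}\eps^{12}$.

\begin{definition}\label{def:good}
A partial coloring $\phi$ is good if the following hold.
\begin{itemize}
\item[\rm(G1)] Every part, and every neighborhood $N(w)$, contains at most $\eta n$ uncolored vertices.
\item[\rm(G2)] For every vertex $w$ and color $j$, there are at most $\eta n$ vertices $u\in N(w)$ such that $j$ is missing in $P(u)$.
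\item[\rm(G3)] Every column of every $M_P$ has at least $\eps n/2$ ones.
\item[\rm(G4)] For every part $P$ there is a matrix $Q_P$ with all entries at least $\eps$ such that $\tr A(M_P-Q_P)^4\leq\eta n^4$.
\end{itemize}
\end{definition}

A different choice of $\psi$ only permutes the columns of $M_P$, so by \eqref{eq:trace} it does not affect these conditions.

\begin{corollary}\label{cor:repair}
Let $n\geq1/\eta$. If an $(n,(1-\eps)n,d)$-system has a good partial coloring, then it has a strong coloring.
\end{corollary}

\begin{proof}
Let $x$ be an uncolored vertex, $P=P(x)$ and $M=M_P$. A \emph{rotation} at $x$ is a triple $(x,y,z)$, where $y,z$ are distinct colored vertices of $P$ and $M_{x,y}M_{y,z}M_{z,x}=1$. It \emph{proposes} the color $\psi(y)$ for $x$, the color $\psi(z)$ for $y$, and the color $\psi(x)$ for $z$.

Row $x$ of $M$ has at least $\eps n$ ones, because $|N(x)|\leq(1-\eps)n$. By (G3), (G4) and Lemma~\ref{lem:trace},
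$$
(M^3)_{x,x}\geq(\eps^3/2-\eta^{1/4})n^2 .
$$
By (G1), at most $2\eta n^2+n\leq3\eta^{1/4}n^2$ pairs $(y,z)$ have an uncolored entry or two equal entries. Since $\eta^{1/4}<\eps^3/16$, there are at least $cn^2$ rotations at $x$, where $c=\eps^3/4$.

Say that rotations at two different uncolored vertices \emph{clash} if they share a vertex, or if they propose the same color for two adjacent vertices. Choose a uniformly random rotation at each uncolored vertex, independently. Fix a rotation $\rho=(x,y,z)$. We bound the expected number of uncolored vertices $x'\neq x$ whose chosen rotation $(x',y',z')$ clashes with $\rho$.

A common vertex requires $x'\in P(x)$ and $\{y',z'\}\cap\{y,z\}\neq\emptyset$. This contributes at most $\eta n\cdot4n/(cn^2)=4\eta/c$.

Next, let $\rho$ propose the color $j$ for the vertex $w$, and let $u\in N(w)$. The rotation $(x',y',z')$ can propose $j$ for $u$ in three ways.
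\begin{itemize}
\item $u=x'$ and $\psi(y')=j$. Then $u$ is uncolored and $x',y'$ are determined, so the probability is at most $1/(cn)$. By (G1) there are at most $\eta n$ such $u$.
\item $u=y'$ and $\psi(z')=j$. Then $y',z'$ are determined, and each of the at most $\eta n$ uncolored vertices $x'\in P(u)$ contributes at most $1/(cn^2)$. There are at most $n$ such $u$.
\item $u=z'$ and $\psi(x')=j$. Then $j$ is missing in $P(u)$ and $x',z'$ are determined, so the probability is at most $1/(cn)$. By (G2) there are at most $\eta n$ such $u$.
\end{itemize}
Each case contributes at most $\eta/c$, and $\rho$ makes three proposals. So the expected number of clashes with $\rho$ is at most $13\eta/c<1/8$.

For every clashing pair of rotations, consider the event that both are chosen. Averaging the last bound over the rotations $\rho$ at $x$, we see that the events involving the choice at $x$ have total probability less than $1/8$. Each event involves two choices. By Theorem~\ref{thm:lll}, the rotations can be chosen without clashes.

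Give the proposed colors to the vertices of the chosen rotations, and keep $\phi$ elsewhere. The result is obtained from $\psi$ by permuting colors within disjoint triples, so it is bijective on each part. Consider an edge of $G$. If neither end was recolored, then the ends have different colors because $\phi$ is proper. If exactly one was, they have different colors by the definition of $M_P$. If both were, then they lie in different parts, hence in different rotations, and these do not clash.
\end{proof}

We now construct a good partial coloring. Until the end of the proof of Proposition~\ref{prop:good}, let $G$ be an $(n,(1-\eps)n,d)$-system with $d=n^{3/4}$, where $n$ is large in terms of $\eps$. Constants implicit in $O(\cdot)$ depend only on $\eps$. A quantity is \emph{negligible} if, for every fixed $r$, it is at most $n^{-r}$ once $n$ is large in terms of $\eps$ and $r$. In particular, no estimate depends on the number of parts. Put
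$$
\lambda=\frac{\eta}{4},\qquad K=\frac{2}{\eps\lambda^2},\qquad T=\left\lceil\frac{3K}{\lambda}\right\rceil,\qquad\delta=\frac{1-\lambda}{T},
$$
so that $3K\delta\leq\lambda$.

Let $G^+$ be obtained from $G$ by turning each part into a clique, and let $\Gamma=G^+\Box K_n$. We call the vertices $(x,i)\in V\times[n]$ of $\Gamma$ \emph{items}. Thus two distinct items $(x,i)$ and $(y,j)$ are adjacent if $x=y$, or if $i=j$ and $xy$ is an edge of $G^+$. All degrees in $\Gamma$ are less than $3n$, and the independent sets of $\Gamma$ are exactly the partial colorings of $G$.

Give each item $\omega$ a \emph{label} $\xi_\omega=(\xi_{\omega,1},\ldots,\xi_{\omega,T})$, where all entries are independent and uniform in $[0,1]$. In round $t=1,\ldots,T$ we say that
\begin{itemize}
\item $\omega$ is \emph{active} if $\xi_{\omega,t}\leq K\delta/n$;
\item $\omega$ is \emph{free} if neither $\omega$ nor any of its neighbors was accepted in an earlier round, and $p_t(\omega)$ denotes the unconditional probability of this event;
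\item $\omega$ is \emph{accepted} if it is free, none of its neighbors is active, and
$$\xi_{\omega,t}\leq\frac{\delta}{n\max\{p_t(\omega),1/K\}}.$$
\end{itemize}
The numbers $p_t(\omega)$ are not random, and they are defined recursively in $t$. An item is active in the round in which it is accepted. So the accepted items form an independent set of $\Gamma$, that is, a partial coloring $\phi$. This is a version of the R\"odl nibble \cite{rodl}. Dividing by the exact probability of being free is a device from online contention resolution; see, for example, \cite{ezra}.

The \emph{history} of an item records whether it is accepted, and in which round. For a set $S$ of items, a random variable is \emph{$S$-local} if it takes values in $[-1,1]$ and is a function of the histories of the items of $S$.

To study such variables we exchange labels between two copies of the process, as in disagreement percolation \cite{berg}. Take two independent labelings $\xi^0,\xi^1$ and independent fair coins $\sigma_\omega\in\{0,1\}$, and put
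$$
\xi_\omega=\xi^{\sigma_\omega}_\omega,\qquad\xi'_\omega=\xi^{1-\sigma_\omega}_\omega .
$$
Then $\xi$ and $\xi'$ are independent labelings. Let $\Lambda$ be the set of items which are active in some round under $\xi^0$ or $\xi^1$. Items belong to $\Lambda$ independently, each with probability at most $2TK\delta/n\leq2K/n$. Let $R_r(S)$ be the set of items at distance at most $r$ from $S\cap\Lambda$ in the induced graph $\Gamma[\Lambda]$.

Fix $\xi^0$ and $\xi^1$. Whatever the coins are, an item outside $\Lambda$ is never active and never accepted. By induction on $t$, whether an item $\omega\in\Lambda$ is accepted in round $t$, under $\xi$ or under $\xi'$, depends only on the coins in $R_t(\{\omega\})$. Flipping all coins interchanges $\xi$ and $\xi'$. Therefore:
\begin{itemize}
\item[$(*)$] if $F$ is $S$-local, then, given $\xi^0$ and $\xi^1$, the difference $F(\xi)-F(\xi')$ has mean zero and depends only on the coins in $R_T(S)$.
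\end{itemize}
The same induction shows that the history of $\omega$ under $\xi$ is determined by the labels within distance $T$ of $\omega$ in $\Gamma$.

\begin{lemma}\label{lem:cov}
Let $F$ be $S$-local and $F'$ be $S'$-local, where $|S|\leq4n$. Then
\begin{itemize}
\item[\rm(a)] $|\Cov(F,F')|\leq2\,\PP(R_{2T}(S)\cap S'\neq\emptyset)$;
\item[\rm(b)] $\EE|R_{2T}(S)|=O(1)$;
\item[\rm(c)] if $S\cap S'=\emptyset$ and every item outside $S'$ has at most $\beta$ neighbors in $S'$, then $|\Cov(F,F')|=O(\beta/n)$.
\end{itemize}
\end{lemma}

\begin{proof}
We have
$$
\Cov(F,F')=\tfrac12\,\EE\left[(F(\xi)-F(\xi'))(F'(\xi)-F'(\xi'))\right].
$$
Condition on $\xi^0,\xi^1$. If $R_{2T}(S)$ avoids $S'$, then $R_T(S)$ and $R_T(S')$ are disjoint, so by $(*)$ the two factors are independent with mean zero. In any case their product is at most $4$ in absolute value. This gives (a).

At most $|S|(3n)^\ell$ paths of length $\ell$ start in $S$, and each lies in $\Lambda$ with probability at most $(2K/n)^{\ell+1}$. Summing over $0\leq\ell\leq2T$ gives (b).

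In the situation of (c), if $R_{2T}(S)$ meets $S'$, then $\Gamma[\Lambda]$ contains a path $\omega_0\ldots\omega_\ell$ with $1\leq\ell\leq2T$, $\omega_0\in S$, $\omega_{\ell-1}\notin S'$ and $\omega_\ell\in S'$. The expected number of such paths is at most
$$
\sum_{\ell=1}^{2T}|S|(3n)^{\ell-1}\beta\,(2K/n)^{\ell+1}=O(\beta/n),
$$
and (a) applies.
\end{proof}

\begin{lemma}\label{lem:conc}
Let $X=\sum_a w_aF_a$ be a sum of at most $n^4$ terms, where $w_a\geq0$, $\sum_aw_a\leq1$, and $F_a$ is $S_a$-local with $|S_a|\leq4n$. Suppose that
\begin{equation}\label{eq:spread}
\sum_{a:\ \omega\in S_a}w_a\leq n^{-1/4}\quad\text{for every item }\omega .
\end{equation}
Then $\PP(|X-\EE X|>\lambda)$ is negligible.
\end{lemma}

\begin{proof}
Put $h=\lceil\log n\rceil$. Consider the sets $S_a$, together with the neighborhoods of all items within distance $2T$ of $\bigcup_aS_a$ in $\Gamma$. These are $n^{O(1)}$ sets of size at most $4n$. Each of them has $h$ or more items in $\Lambda$ with probability at most $(8K)^h/h!$, which is negligible. So, outside an event of negligible probability, each has fewer than $h$ items in $\Lambda$. Fix $\xi^0,\xi^1$ with this property.

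By $(*)$, the variable $Y=X(\xi)-X(\xi')$ has mean zero, and flipping the coin at $\omega$ changes it by at most $4c_\omega$, where
$$
c_\omega=\sum_{a:\ \omega\in R_T(S_a)}w_a .
$$
Since $|R_T(S_a)|\leq h^{T+2}$, we have $\sum_\omega c_\omega\leq h^{T+2}$. If $\omega\in R_T(S_a)$, then $S_a$ meets the set $R_T(\{\omega\})$, and this set has at most $h^{T+1}$ items. So \eqref{eq:spread} gives $c_\omega\leq h^{T+1}n^{-1/4}$. Hence $\sum_\omega c_\omega^2\leq h^{2T+3}n^{-1/4}$. Applying Theorem~\ref{thm:mcd} and then removing the conditioning, we find that $q=\PP(|Y|>\lambda/3)$ is negligible.

As $X(\xi)$ and $X(\xi')$ are independent, there is a number $s\in[-1,1]$ with $\PP(|X-s|>\lambda/3)\leq q$. Then $|\EE X-s|\leq\lambda/3+2q\leq2\lambda/3$, and so $\PP(|X-\EE X|>\lambda)\leq q$.
\end{proof}

\begin{lemma}\label{lem:marg}
Every item is accepted with probability between $(1-2\lambda)/n$ and $(1-\lambda)/n$.
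\end{lemma}

\begin{proof}
The entries used in round $t$ are independent of the earlier rounds. So $\omega$ is accepted in round $t$ with probability
\begin{equation}\label{eq:round}
\frac{p_t(\omega)}{\max\{p_t(\omega),1/K\}}\cdot\frac{\delta}{n}\cdot\left(1-\frac{K\delta}{n}\right)^{\deg_\Gamma\omega}.
\end{equation}
This is at most $\delta/n$, which gives the upper bound.

Let $\omega=(x,i)$ and $P=P(x)$. Let $F_1,F_2,F_3$ be the indicators of the events that, before round $t$, no item was accepted in
$$
\{x\}\times[n],\qquad(P\setminus\{x\})\times\{i\},\qquad N(x)\times\{i\},
$$
respectively. Then $p_t(\omega)=\EE F_1F_2F_3$. By the upper bound and the union bound, $\EE F_1\geq\lambda$, $\EE F_2\geq\lambda$ and $\EE F_3\geq\eps$.

An item outside $\{x\}\times[n]$ has at most one neighbor in that set, so Lemma~\ref{lem:cov}(c) gives $\Cov(F_2F_3,F_1)=O(1/n)$. The set $P\times\{i\}$ is disjoint from $N(x)\times\{i\}$, and an item outside it has at most $d$ neighbors in it. So the same lemma gives $\Cov(F_3,F_2)=O(d/n)$. Therefore
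$$
p_t(\omega)\geq\eps\lambda^2-O(n^{-1/4})\geq1/K .
$$
It follows that \eqref{eq:round} is at least $(1-3K\delta)\delta/n\geq(1-\lambda)\delta/n$. An item is accepted at most once, so summing over $t$ gives at least $(1-\lambda)^2/n\geq(1-2\lambda)/n$.
\end{proof}

\begin{proposition}\label{prop:good}
If $n$ is large in terms of $\eps$, then every $(n,(1-\eps)n,n^{3/4})$-system has a good partial coloring, and hence a strong coloring.
\end{proposition}

\begin{proof}
We express each requirement of Definition~\ref{def:good} through a variable $X$ of the kind considered in Lemma~\ref{lem:conc}. The sets $\{x\}\times[n]$ and $P\times\{j\}$ are cliques of $\Gamma$, so each contains at most one accepted item. By Lemma~\ref{lem:marg}, a given vertex is uncolored with probability at most $2\lambda$, and a given color is missing in a given part with probability at most $2\lambda$.

\smallskip
(G1) Let $W$ be a part or a neighborhood, and let $nX$ be the number of uncolored vertices in $W$. The term of $x\in W$ has weight $1/n$ and is $(\{x\}\times[n])$-local. These sets are disjoint, so \eqref{eq:spread} holds. Also $\EE X\leq2\lambda$.

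\smallskip
(G2) Given $w$ and $j$, let $nX$ be the number of $u\in N(w)$ such that $j$ is missing in $P(u)$. The term of $u$ is $(P(u)\times\{j\})$-local. An item lies in this set for at most $d$ vertices $u\in N(w)$, so \eqref{eq:spread} holds. Again $\EE X\leq2\lambda$.

\smallskip
(G3) Let $g(x,i)$ be the indicator of the event that no neighbor of $x$ has color $i$ under $\phi$. It is $(N(x)\times\{i\})$-local, and $\EE g(x,i)\geq\eps$ by Lemma~\ref{lem:marg}. Note that $(M_P)_{y,z}=g(y,\psi(z))$. Given $P$ and $i$, let $nX=\sum_{y\in P}g(y,i)$. An item lies in $N(y)\times\{i\}$ for at most $d$ vertices $y\in P$, so \eqref{eq:spread} holds. Here $\EE X\geq\eps$.

\smallskip
(G4) Put $\mu(x,i)=\EE g(x,i)$ and $b(x,i)=g(x,i)-\mu(x,i)$, and let $(Q_P)_{y,z}=\mu(y,\psi(z))\geq\eps$. By \eqref{eq:trace} we have $\tr A(M_P-Q_P)^4=2n^4X$, where
$$
X=\frac1{n^4}\sum_{x,y\in P}\ \sum_{i,j\in[n]}b(x,i)\,b(y,i)\,b(y,j)\,b(x,j).
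$$
Each term is local to $(N(x)\cup N(y))\times\{i,j\}$, a set of size at most $4n$. An item lies in this set for at most a fraction $(2d/n)(2/n)$ of the quadruples, so \eqref{eq:spread} holds.

To estimate $\EE X$, fix $x$ and $i$, and put $S=N(x)\times\{i\}$. The first factor $b(x,i)$ is $S$-local with mean zero. The product of the other three factors is local to
$$
S'_{y,j}=(N(y)\times\{i\})\cup(V\times\{j\}).
$$
An item lies in $S'_{y,j}$ for at most $dn+n$ pairs $(y,j)\in P\times[n]$. By Lemma~\ref{lem:cov}(a) and (b),
\begin{align*}
\sum_{y,j}\bigl|\EE\, b(x,i)b(y,i)b(y,j)b(x,j)\bigr|
&\leq2\sum_{y,j}\PP\bigl(R_{2T}(S)\cap S'_{y,j}\neq\emptyset\bigr)\\
&\leq2(dn+n)\,\EE|R_{2T}(S)|=O(dn).
\end{align*}
Summing over $x$ and $i$ gives $|\EE X|=O(d/n)\leq\lambda$.

\smallskip
Since $4\lambda=\eta\leq\eps/2$, the coloring $\phi$ is good provided that $|X-\EE X|\leq\lambda$ for all the variables above. By Lemma~\ref{lem:conc}, each failure has negligible probability. Each variable is associated with a vertex $w$ or with a part; assign it to $v=w$ or to a vertex $v$ of that part. Every vertex $v$ receives $O(n)$ variables, and they are determined by the labels within distance $T+3$ of $(v,1)$ in $\Gamma$. So each failure overlaps $n^{O(1)}$ failures, and Theorem~\ref{thm:lll} gives a good partial coloring. Corollary~\ref{cor:repair} turns it into a strong coloring.
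\end{proof}

It remains to pass from local degree $n^{3/4}$ to local degree $\gamma n$. We do this by repeated random halving, as in \cite{alon92,loh}.

\begin{lemma}\label{lem:halve}
Let $n$ be larger than an absolute constant, and let $\alpha\leq1$. The vertices of an $(n,\alpha n,\beta n)$-system can be divided into two sides, having $m=\lfloor n/2\rfloor$ and $m=\lceil n/2\rceil$ vertices in every part respectively, so that each side induces an $(m,\alpha'm,\beta'm)$-system with $\alpha'=\alpha+3n^{-1/3}$ and $\beta'=\beta+3n^{-1/3}$.
\end{lemma}

\begin{proof}
Divide the parts independently and uniformly at random. For each side, each vertex $x$, and each non-empty set $W$ of the form $N(x)$ or $N(x)\cap P$, consider the event that the side contains more than $|W|m/n+n^{2/3}$ vertices of $W$. By Theorem~\ref{thm:hoef}, its probability is at most $\exp(-2n^{1/3})$. Each event involves at most $n$ parts. At most $n^2$ vertices have a neighbor in a given part, so each part is involved in at most $4n^2$ events. By Theorem~\ref{thm:lll}, all these events can be avoided. Finally, $n^{2/3}\leq3n^{-1/3}m$.
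\end{proof}

\begin{theorem}\label{thm:main}
For every $0<\eps<1$ there is $\gamma>0$ such that, for all $n$, every $(n,(1-\eps)n,\gamma n)$-system has a strong coloring. Equivalently, its vertex set is the disjoint union of $n$ independent transversals.
\end{theorem}

\begin{proof}
Let $n_0$ be large in terms of $\eps$, and put $\gamma=1/n_0$. If $n<n_0$, then the local degree is less than $1$, so there are no edges and nothing to prove.

Otherwise apply Lemma~\ref{lem:halve}, and apply it again to every resulting system whose parts have size at least $n_0$. Each step multiplies the part size by a factor between $1/3$ and $2/3$. So along any sequence of steps, each of the parameters $\alpha$ and $\beta$ grows in total by at most
$$
3n_0^{-1/3}\sum_{j\geq0}(2/3)^{j/3}\leq24n_0^{-1/3}\leq\eps/2 .
$$
In particular $\alpha\leq1$ at every step. Each final system has parts of some size $m$ with $n_0/3\leq m<n_0$, maximum degree at most $(1-\eps/2)m$, and local degree at most
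$$
(\gamma+24n_0^{-1/3})m\leq25m^{2/3}\leq m^{3/4}.
$$
By Proposition~\ref{prop:good}, with $\eps/2$ in place of $\eps$, it splits into $m$ independent transversals. The final systems are induced subgraphs of $G$ which partition $V$, and each of them meets every part. So these transversals together form the required decomposition.
\end{proof}

\begin{corollary}\label{cor:packing}
For every $\eps>0$ there is $\Delta_0$ such that the following hold whenever $\Delta\geq\Delta_0$ and $n\geq(1+\eps)\Delta$.
\begin{itemize}
\item[\rm(a)] Every graph $H$ of maximum degree at most $\Delta$ satisfies $\chi_l^\star(H)\leq\chi_c^\star(H)\leq n$.
\item[\rm(b)] Let $L$ assign $n$-element lists to the vertices of an arbitrary graph. If, for every vertex $v$, each color of $L(v)$ appears in the lists of at most $\Delta$ neighbors of $v$, then there is an $L$-packing.
\end{itemize}
\end{corollary}

\begin{proof}
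Every $n$-fold cover of $H$ in (a), and the cover defined by $L$ in (b), is an $(n,\Delta,1)$-system. Apply Theorem~\ref{thm:main} with $\eps/(1+\eps)$ in place of $\eps$, and take $\Delta_0=1/\gamma$.
\end{proof}

\section{Conclusions}

Theorem~\ref{thm:main} settles the conjecture of Loh and Sudakov. The degree bound $(1-\eps)n$ cannot be raised to $n$, since the cover of $K_{n+1}$ given by identical $n$-element lists is an $(n,n,1)$-system with no independent transversal. This example and Corollary~\ref{cor:packing} give
$$
\max_{\Delta(H)\leq\Delta}\chi_l^\star(H)=(1+o(1))\Delta,\qquad
\max_{\Delta(H)\leq\Delta}\chi_c^\star(H)=(1+o(1))\Delta,
$$
and in particular $\chi_c^\star(K_k)=(1+o(1))k$.

We have not proved the exact bounds in \eqref{eq:conj}, nor the exact form of the Fischer--K\"uhn--Osthus conjecture. Our argument needs transfer matrices with a positive proportion of ones, and for $H=K_{\Delta+1}$ with identical lists of size $\Delta+O(1)$ this proportion tends to zero as the coloring nears completion. A natural next question is whether $\chi_c^\star(H)\leq\Delta+O(\Delta^{1-c})$ for some absolute constant $c>0$.

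\end{document}
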